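# Nuclear triples of C\*-algebras and $B(H)\otimes B(H)\otimes B(H)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Kirchberg, two commuting von Neumann algebras can be approximated in moments by matrices acting on the two legs of a tensor product, as soon as one of them is Connes embeddable. We show that this fails for three commuting algebras, even when all three are embeddable II$_1$ factors. Hence the inclusion $C^*(F_\infty)\subset B(H)$ does not induce a bounded map from the minimal tensor cube to the maximal one.

As an application, a tensor product of three non-nuclear C\*-algebras with the local lifting property always has more than one C\*-norm. In particular, a C\*-algebra $A$ with this property is nuclear if and only if
$$A\otimes_{\min}A\otimes_{\min}A=A\otimes_{\max}A\otimes_{\max}A .$$
By an example of Pisier, three factors cannot be replaced by two.

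**Plan.**

0. Introduction and background.
1. An invariant state attached to a state on three algebras.
2. Three commuting group factors.
3. Applications to $B(H)\otimes B(H)\otimes B(H)$ and the local lifting property.
4. Tensor products with arbitrary further factors.

## §0. Introduction and background

Call a finite family $(A_1,\dots,A_d)$ of non-zero C\*-algebras *nuclear* if the algebraic tensor product $A_1\otimes\cdots\otimes A_d$ has only one C\*-norm. Write $\mathscr C=C^*(F_\infty)$ and $\mathscr B=B(\ell_2)$. Kirchberg [Ki1, Ki2] proved that
$$\mathscr C\otimes_{\min}\mathscr B=\mathscr C\otimes_{\max}\mathscr B. \tag{0.1}$$
He also showed that $A$ has the weak expectation property (WEP) iff $(A,\mathscr C)$ is nuclear, and that $A$ has the local lifting property (LLP) iff $(A,\mathscr B)$ is nuclear. An algebra with the WEP and an algebra with the LLP always form a nuclear pair.

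The question behind the paper of Junge and Pisier [JP] is whether the nuclearity of $A$ can be recognized by tensoring $A$ with itself. Kirchberg [Ki1] had found non-nuclear algebras for which $(A,A^{op})$ is nuclear. Junge and Pisier showed that $\mathscr B$ is not one of them. Later Pisier [P2] constructed a non-nuclear algebra with both the WEP and the LLP. For this algebra both $(A,A)$ and $(A,A^{op})$ are nuclear.

We show that, for algebras with the LLP, a third factor restores the criterion.

> *If each of three non-nuclear C\*-algebras has the LLP or is a von Neumann algebra, then their tensor product has more than one C\*-norm* (Corollary 3.6).

The hypothesis actually used concerns only operator spaces. It is that the finite dimensional subspaces of $\mathscr C$ embed into each algebra with uniformly bounded distortion (Theorem 3.4).

The reason is a new obstruction to approximating commuting algebras by tensor products. Call a von Neumann algebra *embeddable* if it embeds into a tracial ultraproduct of matrix algebras. Suppose that $M_1,M_2$ commute and that $M_1$ is embeddable. Then (0.1) implies that the product of any two $*$-homomorphisms $\mathscr C\to M_i$ is continuous on $\mathscr C\otimes_{\min}\mathscr C$. So, for two algebras, non-embeddability is the only obstruction. This is the link between the problems of Connes and Tsirelson [J+, F], both settled negatively in [JNVWY]. For three algebras there is a second obstruction.

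> *There are three commuting embeddable II$_1$ factors $M_i$ and $*$-homomorphisms $\mathscr C\to M_i$ whose product is not continuous on $\mathscr C\otimes_{\min}\mathscr C\otimes_{\min}\mathscr C$, nor even on $\mathscr C\otimes_{\min}(\mathscr C\otimes_{\max}\mathscr C)$* (Theorem 2.3).

The closest earlier results are the following. Ozawa [O1] proved that $\mathscr B\otimes_{\min}\mathscr B$ fails the WEP. It was recently shown that $C^*(F_2\times F_2)$ fails the LLP; see [R, §1] for references. Roydor [R, Theorems D and F] then proved that a tensor product of two separable unital non-nuclear algebras never has the LLP, and that $\mathscr B\otimes_{\max}\mathscr B$ forms a nuclear pair only with nuclear algebras. Read as statements about triples, all of these have $\mathscr B$ as a factor. They do not decide the case of three algebras with the WEP and the LLP, in which every pair is nuclear.

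Our proof starts from a state on the minimal tensor product of three algebras. We discard the second algebra and represent what remains by a vector in the standard form. This produces an invariant state for a representation built from the first algebra alone (§1). We apply this to a state constructed from an arbitrary finitely generated group $\Gamma$, and conclude that $\Gamma$ must be hyperlinear (§2). The three algebras involved are embeddable whatever $\Gamma$ is. The applications are in §3. In §4 we allow further factors on which no assumption is made.

Two limitations should be stated. First, we use the existence of a non-hyperlinear group, so we do not obtain a new solution of Connes' problem. Second, we do not prove the criterion for arbitrary C\*-algebras. Whether some non-nuclear $A$ without the LLP has a unique C\*-norm on $A\otimes A\otimes A$ remains open.

We now collect the facts to be used. General references are [BO] and [O2]. The symbol $\otimes$ between algebras denotes the algebraic tensor product. A subfamily of a nuclear family is nuclear, because the minimal and maximal norms are associative cross norms. A $*$-homomorphism which is bounded for a C\*-norm is contractive for it.

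**Decomposable maps** ([H2]; see also [JP, §4]). Completely positive contractions have decomposable norm at most $1$, and this norm is submultiplicative under composition. If $M$ is an injective von Neumann algebra and $E\subset A$ is a subspace, every completely bounded $u:E\to M$ has an extension $\tilde u:A\to M$ with
$$\|\tilde u\|_{dec}=\|u\|_{cb}. \tag{0.2}$$
For a decomposable map $u:A\to B$ and any C\*-algebra $D$,
$$\|u\otimes \mathrm{id}:A\otimes_{\max}D\to B\otimes_{\max}D\|\le\|u\|_{dec}. \tag{0.3}$$

**The standard form** ([H1]). A von Neumann algebra $\mathcal N$ acts on a Hilbert space $L_2(\mathcal N)$ with a conjugation $J$ and a self-dual cone $P$. One has $J\mathcal NJ=\mathcal N'$, and $xJxJ(P)\subset P$ for $x\in\mathcal N$. Each normal state $\rho$ is the vector state of a unique $\xi_\rho\in P$, and
$$\|\xi_\rho-\xi_{\rho'}\|^2\le\|\rho-\rho'\|. \tag{0.4}$$
In particular, for a unitary $v\in\mathcal N$, the vector of the state $\rho(v^*\cdot v)$ is $vJvJ\xi_\rho$.

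A countable group is *hyperlinear* if it embeds into the unitary group of a tracial ultraproduct of matrix algebras. This holds iff it holds for all finitely generated subgroups. The next statement goes back to Connes and Kirchberg; see [BO, Theorem 6.2.7].

**Proposition 0.1.** *Let $\pi$ be a unitary representation of a countable group $G$ on $\mathcal H$. Let $\omega$ be a state on $B(\mathcal H)$ which is invariant under conjugation by $\pi(G)$. Then there is a homomorphism $\beta$ from $G$ to the unitary group of a tracial ultraproduct of matrix algebras such that $\operatorname{tr}\beta(g)=\omega(\pi(g))$ for all $g$.*

The following theorem is due to Alekseev, Liu and Thom [ALT], building on [T].

**Theorem 0.2.** *There is a finitely generated group which is not hyperlinear.*

Finally we record a reduction to the separable case.

**Lemma 0.3.** *A unital non-nuclear C\*-algebra $A$ contains a separable unital non-nuclear C\*-subalgebra $A_0$ such that every nuclear family containing $A$ stays nuclear when $A$ is replaced by $A_0$. In particular, $A_0$ has the LLP if $A$ does.*

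**Proof.** Choose $D_0$ and $t=\sum x_i\otimes y_i\in A\otimes D_0$ with $\|t\|_{\max}>\|t\|_{\min}$. By [Ki1, Lemma 3.4], the $x_i$ lie in a separable unital subalgebra $A_0$ such that $A_0\otimes_{\max}D\to A\otimes_{\max}D$ is isometric for every $D$. This subalgebra has the stated properties. ∎

## §1. An invariant state attached to a state on three algebras

The following theorem is the main tool. In its proof we restrict the standard vector of a bipartite state to one party and its conjugate. In mathematical physics this is known as the reflected state of the canonical purification [DF].

**Theorem 1.1.** *Let $A,B,C$ be unital C\*-algebras and let $\varphi$ be a state on $A\otimes_{\min}(B\otimes_{\max}C)$. Let $g\mapsto a_g$ be a homomorphism from a group $G$ to the unitary group of $A$. Suppose that for each $g\in G$ we are given unitaries $b_g\in B$ and $c_g\in C$ such that*
$$\varphi(a_g\otimes b_g\otimes c_g)=1. \tag{1.1}$$
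*Then there are a unitary representation $\pi$ of $G$ on a Hilbert space $\mathcal H$ and a state $\omega$ on $B(\mathcal H)$, invariant under conjugation by $\pi(G)$, such that $\tau(g)=\omega(\pi(g))$ is real and has the following properties.*

(i) *If $c_g=1$, then $\tau(g)=1$.*

(ii) *For all $g\in G$ and all contractions $x\in A$, $y\in C$,*
$$\big|\varphi(a_g^*xa_g\otimes1\otimes y)-\varphi(x\otimes1\otimes y)\big|^2\le 8\,(1-\tau(g)).$$

No multiplicativity is required of $g\mapsto b_g$ or $g\mapsto c_g$.

**Proof.** Represent $A$ faithfully and unitally on $H_1$. Represent $B\otimes_{\max}C$ faithfully and unitally on $H_2$, with infinite multiplicity. We regard $B$ and $C$ as commuting subalgebras of $B(H_2)$.

Convex combinations of vector states are weak\* dense in the state space of $A\otimes_{\min}(B\otimes_{\max}C)\subset B(H_1\otimes H_2)$. Because of the infinite multiplicity, they are themselves vector states. Thus $\varphi$ is the limit of the states given by a net of unit vectors $\psi_\alpha\in H_1\otimes H_2$. By (1.1),
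$$\|(a_g\otimes b_gc_g)\psi_\alpha-\psi_\alpha\|\to0\qquad(g\in G). \tag{1.2}$$

Put $\mathcal N=B(H_1)\,\bar\otimes\, C''$, and let $\rho_\alpha$ be the normal state defined on $\mathcal N$ by $\psi_\alpha$. The unitary $v_g=a_g\otimes c_g$ belongs to $\mathcal N$, while $1\otimes b_g$ commutes with $\mathcal N$. Hence $\rho_\alpha(v_g^*\cdot v_g)$ is the state defined by the vector $(a_g\otimes b_gc_g)\psi_\alpha$. So (1.2) gives
$$\|\rho_\alpha(v_g^*\cdot v_g)-\rho_\alpha\|\to0 .$$
Now let $\mathcal N$ act in standard form, and let $\xi_\alpha\in P$ be the vector of $\rho_\alpha$. By (0.4),
$$\|v_gJv_gJ\xi_\alpha-\xi_\alpha\|\to0. \tag{1.3}$$

On $L_2(\mathcal N)$, the algebras $B(H_1)\otimes1$ and $J(B(H_1)\otimes1)J$ are commuting type I factors. They generate a type I factor $\mathcal D$, which we identify with $B(\mathcal H)$. Define
$$\pi(g)=(a_g\otimes1)\,J(a_g\otimes1)J,\qquad d_g=(1\otimes c_g)\,J(1\otimes c_g)J .$$
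Then $\pi$ is a homomorphism from $G$ to the unitary group of $\mathcal D$. The unitary $d_g$ commutes with $\mathcal D$, and $v_gJv_gJ=\pi(g)d_g$.

Let $\omega_\alpha$ be the state defined on $\mathcal D$ by $\xi_\alpha$. Passing to a subnet, we may assume that $\omega_\alpha$ converges weak\* to a state $\omega$. For $T\in\mathcal D$,
$$\omega_\alpha(\pi(g)^*T\pi(g))=\langle T\pi(g)d_g\xi_\alpha,\ \pi(g)d_g\xi_\alpha\rangle .$$
By (1.3), $\omega$ is therefore invariant under conjugation by $\pi(g)$. Since $\xi_\alpha$ and $\pi(g)\xi_\alpha$ both belong to $P$, the number
$$\tau(g)=\lim_\alpha\langle\pi(g)\xi_\alpha,\xi_\alpha\rangle$$
is real.

If $c_g=1$, then $d_g=1$, and (1.3) gives $\tau(g)=1$. This is (i).

For (ii), put $T=x\otimes y\in\mathcal N$. Then
$$\varphi(x\otimes1\otimes y)=\lim_\alpha\langle T\xi_\alpha,\xi_\alpha\rangle,\qquad
\varphi(a_g^*xa_g\otimes1\otimes y)=\lim_\alpha\langle T\pi(g)\xi_\alpha,\pi(g)\xi_\alpha\rangle .$$
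The two inner products differ by at most $2\|\pi(g)\xi_\alpha-\xi_\alpha\|$. The square of this quantity tends to $8(1-\tau(g))$. ∎

**Remark.** The minimal norm is what allows us to enlarge $A$ to all of $B(H_1)$ while keeping it in the commutant of $B$ and $C$. This is why $\mathcal D$ is of type I, so that Proposition 0.1 applies.

## §2. Three commuting group factors

Let $\Gamma=F/N$, where $F$ is a free group of finite rank and $N$ is a normal subgroup. Let $L=\bigoplus_\Gamma\mathbb Z/2$. The group $F$ acts on $L$ by left translation of the coordinates, and $N$ acts trivially. Put
$$W=L\rtimes F .$$
We write elements of $W$ as $\ell g$, with $\ell\in L$ and $g\in F$. Let $z\in L$ be the generator of the copy of $\mathbb Z/2$ at the identity of $\Gamma$. We write $VN(G)$ for the von Neumann algebra of a group $G$.

The first lemma is a standard argument with partial permutations.

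**Lemma 2.1.** *$VN(W)$ and $VN(F\times F)$ are embeddable, whatever the group $\Gamma$.*

**Proof.** The group $F\times F$ is residually finite, which settles the second case. For $W$, it suffices to show that its canonical trace, pulled back to $\langle z\rangle*F$, is a pointwise limit of pullbacks of canonical traces of residually finite groups.

Let $Y\subset\Gamma$ be a finite set containing the identity $e$. For each free generator $s$, extend the partial bijection $y\mapsto sy$ of $Y$ to a permutation of $Y$. This defines an action $(g,y)\mapsto g\cdot y$ of $F$ on $Y$. The group $W_Y=(\mathbb Z/2)^Y\rtimes F$ contains $F$ with finite index, so it is residually finite. We map $\langle z\rangle*F$ to $W_Y$ by the identity on $F$ and by sending $z$ to the generator at $e$.

Every element of $\langle z\rangle*F$ has the form
$$p=(g_1zg_1^{-1})\cdots(g_mzg_m^{-1})\,g .$$
It is trivial in $W$ iff $g=e$ and each point of $\Gamma$ occurs an even number of times among the $g_iN$. It is trivial in $W_Y$ iff the same holds with $g_i\cdot e$ in place of $g_iN$. Once $Y$ contains the images of all terminal segments of the reduced words $g_i$, we have $g_i\cdot e=g_iN$ for every $i$. The two conditions then agree. ∎

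Now put $G_1=W$, $G_2=F\times F$ and $G_3=W$. In $G_1\times G_2\times G_3$ consider
$$K=\big\{(\ell g,\ (g,h),\ \ell h)\ :\ \ell\in L,\ \ g,h\in F,\ \ gN=hN\big\}. \tag{2.1}$$
This is a subgroup, because $g$ and $h$ act in the same way on $L$ when $gN=hN$. Its projection to $G_2$ is Mihailova's fibre product [M].

Let $\sigma$ be the representation of $G_1\times G_2\times G_3$ on $\ell_2((G_1\times G_2\times G_3)/K)$, and put $M_i=\sigma(G_i)''$. These three von Neumann algebras commute. By (2.1), each $G_i$ meets $K$ trivially. Being normal, $G_i$ therefore acts freely on the coset space. So $\sigma|_{G_i}$ is a multiple of the regular representation, and
$$M_i\cong VN(G_i).$$

Choose surjective homomorphisms $q_i:F_\infty\to G_i$, and let $\theta_i:\mathscr C\to M_i$ be the $*$-homomorphism defined by $\sigma q_i$. Denote the product of these maps by $\theta$:
$$\theta(x_1\otimes x_2\otimes x_3)=\theta_1(x_1)\theta_2(x_2)\theta_3(x_3).$$

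**Proposition 2.2.** *If $\theta$ is bounded for the norm of $\mathscr C\otimes_{\min}(\mathscr C\otimes_{\max}\mathscr C)$, then $\Gamma$ is hyperlinear.*

**Proof.** Under this assumption, $\varphi(t)=\langle\theta(t)\delta_K,\delta_K\rangle$ extends to a state on $\mathscr C\otimes_{\min}(\mathscr C\otimes_{\max}\mathscr C)$. We regard $F_\infty$ as a group of unitaries in $\mathscr C$. For $x_1,x_2,x_3\in F_\infty$,
$$\varphi(x_1\otimes x_2\otimes x_3)=1_K\big(q_1(x_1),q_2(x_2),q_3(x_3)\big).$$

Since $F$ is free, there is a homomorphism $g\mapsto a_g$ from $F$ to $F_\infty$ with $q_1(a_g)=g$. Choose $b_g,c_g\in F_\infty$ as follows:
$$q_2(b_g)=(g,e),\quad c_g=1\quad\text{if }g\in N;\qquad\quad q_2(b_g)=(g,g),\quad q_3(c_g)=g\quad\text{if }g\notin N .$$
In both cases the corresponding triple lies in $K$, so (1.1) holds. Let $\tau$ be the function on $F$ given by Theorem 1.1. By part (i), $\tau=1$ on $N$.

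Choose $x,y\in F_\infty$ with $q_1(x)=q_3(y)=z$. Since $(z,e,z)\in K$, we have $\varphi(x\otimes1\otimes y)=1$. If $g\notin N$, then $g^{-1}zg\ne z$. Hence $(g^{-1}zg,e,z)\notin K$, and $\varphi(a_g^*xa_g\otimes1\otimes y)=0$. Part (ii) gives
$$\tau(g)\le 7/8\qquad(g\notin N).$$

By Proposition 0.1, there is a homomorphism $\beta$ from $F$ to the unitary group of a tracial ultraproduct of matrix algebras with $\operatorname{tr}\beta(g)=\tau(g)$. A unitary in such an ultraproduct equals $1$ iff its trace is $1$. So the kernel of $\beta$ is exactly $N$, and $\Gamma$ is hyperlinear. ∎

**Theorem 2.3.** *There are three commuting embeddable II$_1$ factors $M_1,M_2,M_3$ on a separable Hilbert space, and unital $*$-homomorphisms $\theta_i:\mathscr C\to M_i$, whose product $\theta$ is unbounded for the norm of*
$$\mathscr C\otimes_{\min}(\mathscr C\otimes_{\max}\mathscr C).$$
*A fortiori, $\theta$ is unbounded for the norm of $\mathscr C\otimes_{\min}\mathscr C\otimes_{\min}\mathscr C$.*

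**Proof.** Take for $\Gamma$ the group of Theorem 0.2, and apply Lemma 2.1 and Proposition 2.2. This $\Gamma$ is infinite and $F$ is non-abelian. So all non-trivial conjugacy classes of $W$ and of $F\times F$ are infinite, and the $M_i$ are II$_1$ factors. ∎

## §3. Applications to $B(H)\otimes B(H)\otimes B(H)$ and the local lifting property

For a finite dimensional operator space $E$ and a C\*-algebra $A$, we use the notation of [JP]:
$$d_{SA}(E)=\inf\{d_{cb}(E,E')\ :\ E'\subset A\}.$$

**Definition 3.1.** A C\*-algebra $A$ is *large*, with constant $\kappa$, if $d_{SA}(E)<\kappa$ for every finite dimensional subspace $E\subset\mathscr C$.

Largeness is invariant under complete isomorphisms, and it passes from a subalgebra to the whole algebra.

**Proposition 3.2.** *Every non-nuclear C\*-algebra with the LLP is large. So is every non-nuclear von Neumann algebra.*

**Proof.** Roydor [R, Theorem A.cb] proved that if $A$ is separable, unital, non-nuclear and has the LLP, then $d_{SA}(E)=1$ for every finite dimensional $E\subset\mathscr C$. Lemma 0.3 removes the separability assumption.

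Suppose that $A$ is not unital. Its unitization $\tilde A$ is covered by the preceding case. Fix $E\subset\mathscr C$ and let $m=\dim E+1$. The algebra $\ell_\infty^m\otimes\mathscr C$ is a quotient of $\mathscr C$ and has the LLP. So its subspace $\ell_\infty^m\otimes E$ embeds completely isometrically into $\mathscr C$. Hence there is an embedding $u:\ell_\infty^m\otimes E\to\tilde A$ with $\|u\|_{cb}\|u^{-1}\|_{cb}<2$. Let $\chi$ be the character of $\tilde A$ with kernel $A$. Since $m>\dim E$, some non-zero $\alpha\in\ell_\infty^m$ satisfies $\chi u(\alpha\otimes x)=0$ for all $x\in E$. Then $u(\alpha\otimes E)\subset A$, so $d_{SA}(E)<2$.

Finally, a non-nuclear von Neumann algebra contains a copy of $\prod_nM_n(\mathbb C)$ by [W, Corollary 1.9]. This product contains $\mathscr C$ by [Ch]. ∎

The next lemma transfers Theorem 2.3 to large algebras.

**Lemma 3.3.** *Let $A$ be large with constant $\kappa$, and let $M$ be an embeddable von Neumann algebra. Let $\mathcal A$ be a separable unital C\*-algebra with the LLP, and let $\vartheta:\mathcal A\to M$ be a unital $*$-homomorphism. For every finite dimensional $E\subset\mathcal A$ there are linear maps $f:E\to A$ and $h:A\to M$ such that*
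$$\|f\|_{cb}\le1,\qquad\|h\|_{dec}\le\kappa,\qquad hf=\vartheta|_E .$$

**Proof.** Let $q:\mathscr C\to\mathcal A$ be a unital surjection. By the LLP there is a complete contraction $s:E\to\mathscr C$ with $qs=\mathrm{id}_E$.

View $M$ inside a tracial ultraproduct $\mathbb M/I$, where $\mathbb M$ is a product of matrix algebras. Let $Q:\mathbb M\to M$ be the quotient map followed by the conditional expectation onto $M$. Unitaries of $\mathbb M/I$ lift to unitaries of $\mathbb M$. Lifting the images of the free generators, we get a $*$-homomorphism $\hat\vartheta:\mathscr C\to\mathbb M$ with $Q\hat\vartheta=\vartheta q$.

Choose an embedding $u:s(E)\to A$ with $\|u\|_{cb}\le1$ and $\|u^{-1}\|_{cb}\le\kappa$. Since $\mathbb M$ is injective, (0.2) gives an extension $\hat h:A\to\mathbb M$ of $\hat\vartheta u^{-1}$ with $\|\hat h\|_{dec}\le\kappa$. Take $f=us$ and $h=Q\hat h$. ∎

**Theorem 3.4.** *If $A_1,A_2,A_3$ are large, then*
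$$A_1\otimes_{\min}A_2\otimes_{\min}A_3\ \ne\ A_1\otimes_{\max}A_2\otimes_{\max}A_3 .$$
*Moreover, no large algebra forms a nuclear pair with $C^*(F_2\times F_2)$.*

**Proof.** Let $\kappa$ be a constant valid for all three algebras, and take $\theta_i$ and $\theta$ from Theorem 2.3. Any $t\in\mathscr C\otimes\mathscr C\otimes\mathscr C$ lies in some $E_1\otimes E_2\otimes E_3$ with $E_i$ finite dimensional. Lemma 3.3 gives $f_i:E_i\to A_i$ and $h_i:A_i\to M_i$ with $h_if_i=\theta_i|_{E_i}$. Put $t'=(f_1\otimes f_2\otimes f_3)(t)$. Then
$$\|t'\|_{\min}\le\|t\|_{\min}. \tag{3.1}$$
Since the $M_i$ commute, three applications of (0.3) give
$$\|\theta(t)\|\le\|(h_1\otimes h_2\otimes h_3)(t')\|_{\max}\le\kappa^3\|t'\|_{\max}. \tag{3.2}$$
If $(A_1,A_2,A_3)$ were nuclear, we would have $\|\theta(t)\|\le\kappa^3\|t\|_{\min}$ for all $t$. This contradicts Theorem 2.3.

For the last assertion, put $D=\mathscr C\otimes_{\max}\mathscr C=C^*(F_\infty\times F_\infty)$. This is the range of a conditional expectation on $C^*(F_2\times F_2)$. So it suffices to show that $(A_1,D)$ is not nuclear. If it were, the same argument with $t'=(f_1\otimes\mathrm{id}\otimes\mathrm{id})(t)$ would give
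$$\|\theta(t)\|\le\kappa\|t'\|_{A_1\otimes_{\max}D}=\kappa\|t'\|_{A_1\otimes_{\min}D}\le\kappa\|t\|_{\mathscr C\otimes_{\min}D}.$$
This again contradicts Theorem 2.3. ∎

For $A_1=\mathscr B$ and $A_1=\mathscr C$, the last assertion recovers the known failure of the LLP and of the WEP for $C^*(F_2\times F_2)$.

Fix a faithful unital representation $\mathscr C\subset\mathscr B$. By (0.1), the norm induced on $\mathscr C\otimes\mathscr C$ by $\mathscr B\otimes_{\max}\mathscr B$ is the minimal one. This underlies the description of the tensor product $\otimes_M$ in [JP, §4]. It has no analogue for three factors.

**Corollary 3.5.** *As $t$ runs over the non-zero elements of $\mathscr C\otimes\mathscr C\otimes\mathscr C$, the ratio*
$$\|t\|_{\mathscr B\otimes_{\max}\mathscr B\otimes_{\max}\mathscr B}\ \big/\ \|t\|_{\min}$$
*is unbounded.*

**Proof.** Take $A=\mathscr B$ and $\mathcal A=\mathscr C$ in the proof of Lemma 3.3. We may then take $q$ to be the identity and $s,u$ to be the inclusions. So (3.2) holds with $t'=t$ and $\kappa=1$, and Theorem 2.3 applies. ∎

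**Corollary 3.6.** *Suppose that each of the non-zero C\*-algebras $A_1,\dots,A_d$ has the LLP or is a von Neumann algebra. If $A_1\otimes\cdots\otimes A_d$ has a unique C\*-norm, then at most two of the $A_i$ are non-nuclear.*

**Proof.** Three non-nuclear members would form a nuclear triple. By Proposition 3.2 they are large, which contradicts Theorem 3.4. ∎

**Corollary 3.7.** *For a C\*-algebra $A$ with the LLP, the following are equivalent.*

(i) *$A$ is nuclear.*

(ii) *$A\otimes A\otimes A$ has a unique C\*-norm.*

(iii) *$A\otimes A^{op}\otimes A$ has a unique C\*-norm.*

**Proof.** Nuclearity and the LLP both pass between $A$ and $A^{op}$. So (i) implies (ii) and (iii), and the converses follow from Corollary 3.6. ∎

Pisier's algebra [P2] shows that the number of factors is optimal in both corollaries.

## §4. Tensor products with arbitrary further factors

We now allow factors about which nothing is assumed except non-nuclearity. The method of this section is Roydor's. It relies on his version of a construction of Berendschot and Vaes [BV], which we recall.

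Let $\Lambda=\Lambda_0\rtimes F_\infty$ be the restricted wreath product of $\bigoplus_{\mathbb N}\mathbb Z/2$ by $F_\infty$. Here $\Lambda_0$ is the base group, and we write $v:\Lambda\to F_\infty$ for the quotient map. The group $\Lambda_0$ is locally finite. The group $\Lambda$ is residually finite, so $VN(\Lambda)$ is embeddable. Let $\lambda_\gamma$ and $u_g$ denote the canonical unitaries of $VN(\Lambda)$ and $\mathscr C$.

Let $X$ be separable, unital and non-nuclear. Let $S\subset F_\infty$ be finite and let $\varepsilon>0$. Then [R, Proposition 2.2] provides a homomorphism $g\mapsto\Upsilon_g$ from $F_\infty$ to the unitary group of $X\otimes VN(\Lambda)$ such that
$$\Upsilon_g\in X\otimes\operatorname{span}\{\lambda_\gamma: v(\gamma)=g\} \tag{4.1}$$
and, for all scalars $\alpha_g$,
$$\Big\|\sum_{g\in S}\alpha_g\Upsilon_g\Big\|_{\rm nor}\ge(1-\varepsilon)\Big\|\sum_{g\in S}\alpha_gu_g\Big\|. \tag{4.2}$$
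Here $\|\cdot\|_{\rm nor}$ is the supremum of the norms in commuting pairs of unital representations $\rho$ of $X$ and $R$ of $VN(\Lambda)$, with $R$ normal.

**Proposition 4.1.** *Let $A$ be large and let $X$ be unital and non-nuclear. If $(X,A,D)$ is a nuclear triple, then $D$ has the WEP.*

**Proof.** By Lemma 0.3 we may assume that $X$ is separable. Let $\kappa$ be a largeness constant for $A$. Fix
$$t=\sum_{g\in S}u_g\otimes y_g\in\mathscr C\otimes D,$$
where $S$ is a finite subset of some $F_n$ and contains $e$. Let $\pi$ be a unitary representation of $F_\infty$ on $\mathcal K$, and let $\nu$ be a representation of $D$ commuting with it. We shall prove that
$$\Big\|\sum_{g\in S}\pi(g)\nu(y_g)\Big\|\le\kappa\|t\|_{\min}. \tag{4.3}$$
This implies $\mathscr C\otimes_{\min}D=\mathscr C\otimes_{\max}D$, as required.

Let $\eta>0$. Apply (4.2) with all $\alpha_g=1$ and $\varepsilon$ small. We obtain $\Upsilon$, a commuting pair $(\rho,R)$ on a Hilbert space $H$, and a unit vector $\xi\in H$, such that the unitaries $T_g=(\rho\cdot R)(\Upsilon_g)$ satisfy $\|\sum_{g\in S}T_g\xi\|^2>|S|^2-\eta^2$. We have $T_e=1$ and
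$$\Big\|\sum_{g\in S}T_g\xi\Big\|^2=|S|^2-\tfrac12\sum_{g,g'\in S}\|T_g\xi-T_{g'}\xi\|^2 .$$
Hence $\|T_g\xi-\xi\|<\eta$ for all $g\in S$.

By (4.1), for each generator $s$ of $F_n$ we can write $\Upsilon_s=(1\otimes\lambda_s)w_s$. Here $w_s$ is a unitary in $X\otimes\mathbb C[\Lambda_1]$, for a finite subgroup $\Lambda_1\subset\Lambda_0$ which we may take independent of $s$. Put $\mathcal A=C^*(F_n*\Lambda_1)$. This algebra has the LLP, because the LLP is stable under full free products [P1]. Let $\vartheta:\mathcal A\to VN(\Lambda)$ be the natural $*$-homomorphism. The formula $\tilde\Upsilon_s=(1\otimes u_s)w_s$ defines a homomorphism from $F_n$ to the unitary group of $X\otimes\mathcal A$, and $(\mathrm{id}\otimes\vartheta)(\tilde\Upsilon_g)=\Upsilon_g$.

Choose a finite dimensional $E\subset\mathcal A$ with $\tilde\Upsilon_g\in X\otimes E$ for $g\in S$. Take $f,h$ from Lemma 3.3 and put
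$$t'=\sum_{g\in S}(\mathrm{id}\otimes f)(\tilde\Upsilon_g)\otimes y_g\ \in\ X\otimes A\otimes D .$$
The triple is nuclear, $f$ is completely contractive, and $\tilde\Upsilon$ is a unitary representation of $F_n$. Therefore
$$\|t'\|_{\max}=\|t'\|_{\min}\le\|t\|_{\min}.$$
Applying $h$ in the middle factor, we get from (0.3)
$$\Big\|\sum_{g\in S}\Upsilon_g\otimes y_g\Big\|_{X\otimes_{\max}VN(\Lambda)\otimes_{\max}D}\le\kappa\|t\|_{\min}. \tag{4.4}$$

By Fell's absorption principle and the normality of $R$, the assignment $\lambda_\gamma\mapsto R(\lambda_\gamma)\otimes\pi(v(\gamma))$ extends to a normal representation of $VN(\Lambda)$ on $H\otimes\mathcal K$. It commutes with $\rho(X)\otimes1$ and with $1\otimes\nu(D)$. By (4.1), the product of these three representations sends the tensor in (4.4) to
$$\sum_{g\in S}T_g\otimes\pi(g)\nu(y_g).$$
Compressing to $\xi\otimes\mathcal K$, we find
$$\Big\|\sum_{g\in S}\pi(g)\nu(y_g)\Big\|\le\kappa\|t\|_{\min}+\eta\sum_{g\in S}\|y_g\| .$$
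Letting $\eta\to0$ proves (4.3). ∎

**Theorem 4.2.** *Let $(A_1,\dots,A_d)$ be a nuclear family of unital non-nuclear C\*-algebras. Suppose that $A_1$ and $A_2$ are large, as happens when they have the LLP. Then $d\le3$. If $d=3$, then all three algebras have the WEP, and $A_3$ is not large. In particular, $A_3$ fails the LLP.*

**Proof.** Suppose that $d\ge4$, and put $D=A_2\otimes_{\min}A_4=A_2\otimes_{\max}A_4$. The triple $(A_3,A_1,D)$ is nuclear, so $D$ has the WEP by Proposition 4.1. Hence $(A_4,A_2,\mathscr C)$ is nuclear. A second application of Proposition 4.1 shows that $\mathscr C$ has the WEP. By [Ki1] this would give a positive answer to Connes' embedding problem, contrary to [JNVWY] and to Theorem 0.2.

Now let $d=3$. Proposition 4.1, applied to $(A_2,A_1,A_3)$, $(A_3,A_1,A_2)$ and $(A_3,A_2,A_1)$, shows that all three algebras have the WEP. The assertions about $A_3$ follow from Theorem 3.4 and Proposition 3.2. ∎

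**Remark.** We do not know whether the case $d=3$ occurs. Nor do we know whether the examples of [Ki1] can be chosen to have a unique C\*-norm on their cube. Our argument uses largeness to reach the factors $VN(W)$ and $VN(F\times F)$. A general non-injective von Neumann algebra need not contain even $VN(F_2)$ as the range of a conditional expectation, and stabilizing does not help [JW, Corollary 5.4]. So removing the hypothesis seems to require a different idea.
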